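\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper]{geometry}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sL}{\mathsf L}
\newcommand{\sC}{\mathsf C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{The Beavers--Joseph--Saffman law for interfaces\\ that cut through the pore lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

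\begin{document}
\maketitle

\begin{abstract}
We study Stokes flow in dimension $d\ge2$ past a porous body that is cut out of a periodic array of grains of size $\eps$. The interface need not be aligned with the array. We derive the slip law of Beavers, Joseph and Saffman with a continuous slip matrix, and we identify its error. Up to $O(\eps^{3/2})$ in $L^2$, the error is the flow generated by the local lattice point discrepancy of the body. This holds under a mild geometric condition, satisfied for instance by all analytic interfaces. With an arbitrarily small loss in the exponent, it holds for every smooth interface and most positions of the array. If $d\ge3$ and the Gaussian curvature does not vanish, the uncorrected law has an error of exact order $\eps^{3/2}$, as for a planar interface. In two dimensions this is false: for a porous disc, the error in the flow rate is, up to $O(\eps^{3/2})$, a multiple of the error term in the Gauss circle problem.
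\end{abstract}

\tableofcontents

\section{Introduction}

Slow viscous flow through a fine periodic array of obstacles is governed by Darcy's law. If the array fills only a part of the domain, one also needs a boundary condition for the free fluid outside. The usual choice goes back to the experiments of Beavers and Joseph \cite{BJ} and to Saffman \cite{Sa}. It lets the fluid slip along the interface in proportion to its shear rate,
\begin{equation}\label{eq:bjs}
u=\eps\,\sL\,\partial_\nu u ,
\end{equation}
where $\eps$ is the pore size, $\nu$ is the normal and $\sL$ is a matrix acting on tangent vectors.

J\"ager and Mikeli\'c \cite{JM96,JM00} proved this law for a planar interface parallel to the layers of the array. They obtained $\sL$ from a periodic boundary layer problem. Marciniak-Czochra and Mikeli\'c \cite{MM} admitted volume forces, with an $L^2$ error $O(\eps^{3/2})$ in the free fluid. Other flow regimes and conditions of higher order were treated in \cite{CGMM,ER21,ER25}, again for planar interfaces.

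Dobbersch\"utz \cite{Do} extended the estimates of \cite{MM} to curved interfaces in two dimensions by bending the array together with the interface. In reference coordinates his interface is still a lattice plane. Wall laws for curved rough boundaries, such as that of Ri \cite{Ri}, also use a microstructure adapted to the surface.

A body that is cut out of a given material has no such property. Its surface meets the lattice in a varying and mostly irrational direction. The boundary layers are then not periodic, and Neuss-Radu \cite{NR} showed that exponential decay is lost in general. For elliptic equations with oscillating coefficients and data on convex domains, this difficulty was overcome by Diophantine methods \cite{GM,AKMP,SZ}. In the present problem there is a second difficulty, since the set of grains depends discontinuously on the position of the interface. Shen \cite{Sh2} treated curved interfaces between two porous media at the level of Darcy's law. We know of no derivation of \eqref{eq:bjs} for a curved interface that cuts through the lattice.

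In this work we remove the alignment hypothesis from the main theorem of \cite{Do}, in every dimension. The law \eqref{eq:bjs} then acquires one more term. Let $b^\eps$ be the signed thickness of the gap between the body and the union of the cells that carry a grain. We show that the boundary value $(\eps\sL+b^\eps)\partial_\nu u$ describes the free flow up to $O(\eps^{3/2})$. The accuracy of \eqref{eq:bjs} thus becomes a question about counting lattice points. For aligned interfaces $b^\eps=0$, and the theorem of \cite{Do} is recovered.

The main idea is to move the interface one grain at a time. A grain that is added at the extreme position of a half-lattice changes the energy by exactly the squared shear rate times the volume of a cell, whatever the direction of the cut and the shape of the grain. The reason is that adding a whole layer of such grains merely translates the half-lattice. This is an analogue of the half-crystal position of Kossel and Stranski in the theory of crystal growth \cite{Ko,St}. It reduces the problem to the average over all positions of the cut, which can be computed without any Diophantine condition. In place of exponential decay we use an algebraic bound for the Green function. It follows from a large-scale Lipschitz estimate of the type introduced by Avellaneda and Lin \cite{AL}, which we prove by the scheme of Armstrong and Smart \cite{AS}. Related estimates are known at rough walls \cite{Ge,HPZ} and inside a porous medium \cite{Sh1}.

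\section{The problem on the pore scale}

\subsection{Geometry and coordinate transformation}

Let $d\ge2$. Let $X$ be $\R^d$ or the cylinder $(\R/L\Z)^{d-1}\times\R$; in the second case we require $L/\eps\in\mathbb N$. Let $\Omega\subset X$ be a bounded smooth domain, and let $D\subset X$ be a smooth open set whose boundary $\Sigma$ is a compact subset of $\Omega$. The porous part is $\Omega_2=\Omega\cap D$. The free part $\Omega_1=\Omega\setminus\overline D$ is assumed connected. We write $n$ for the unit normal of $\Sigma$ pointing into $\Omega_1$, $\rho$ for the signed distance to $\Sigma$ (negative in $D$), and $\Pi$ for the nearest point projection onto $\Sigma$.

As in \cite{Do}, the medium may be deformed by a smooth orientation-preserving diffeomorphism $\psi$ of $X$, with Jacobian matrix $F$. Physical objects carry a tilde. Thus $\tilde\Omega=\psi(\Omega)$, and $\tilde\Sigma=\psi(\Sigma)$ has the normal $\nu=F^{-T}n/|F^{-T}n|$. For an undeformed medium, take $\psi=\mathrm{id}$ and ignore the tildes.

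Velocities are transformed by the Piola rule $u=(\det F)F^{-1}\tilde u\circ\psi$, which preserves solenoidality. Forces are transformed by $f=F^T\tilde f\circ\psi$. Then $\int\tilde f\cdot\tilde\phi=\int f\cdot\phi$. We put $a(u,\phi)=\int\nabla\tilde u:\nabla\tilde\phi$. This form has smooth coefficients, and its principal part, frozen at a point, is
\[
a_F(u,\phi)=(\det F)^{-1}\int (F\,\nabla u\,F^{-1}):(F\,\nabla\phi\,F^{-1}).
\]

\subsection{The $\eps$-periodic problem}

Let $Y=[-\frac12,\frac12)^d$. The grain $Y_S$ is a nonempty smooth open set, compactly contained in the interior of $Y$, such that $Y\setminus\overline{Y_S}$ is connected. The lattice is $\Lambda=\Z^d+z_0$, where $z_0\in Y$ is arbitrary and may depend on $\eps$. For $A\subset\Lambda$, let $V_A$ be the space of solenoidal fields in $H^1_0(\Omega)^d$ that vanish on the grains $\eps(k+Y_S)$, $k\in A$.

We keep the grains whose centres lie in the body:
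\[
A^\eps=\{k\in\Lambda:\eps k\in D\},\qquad \Omega^\eps=\Omega\setminus\bigcup_{k\in A^\eps}\eps(k+\overline{Y_S}).
\]
Given a smooth force $\tilde f$, we consider
\begin{equation}\label{eq:micro}
-\Delta\tilde u^\eps+\nabla\tilde p^\eps=\tilde f,\quad \dv\tilde u^\eps=0\quad\text{in }\tilde\Omega^\eps,\qquad \tilde u^\eps=0\quad\text{on }\partial\tilde\Omega^\eps .
\end{equation}
That is, $u^\eps\in V_{A^\eps}$ and $a(u^\eps,\phi)=\int f\cdot\phi$ for all $\phi\in V_{A^\eps}$.

Let $D^\eps$ be the union of the cells $\eps(k+Y)$, $k\in A^\eps$. The \emph{discrepancy} of the body is the function
\[
b^\eps(x)=\int_{-d\eps}^{d\eps}(1_D-1_{D^\eps})(x+tn(x))\,dt,\qquad x\in\Sigma .
\]
Clearly $|b^\eps|\le C\eps$. In physical units the discrepancy is $\tilde b^\eps\circ\psi=b^\eps/|F^{-T}n|$.

The setting of \cite{Do} is the case where $d=2$, $X$ is the cylinder, $D=\{x_2<0\}$, $z_0=(-\frac12,-\frac12)$ and $\psi$ is a vertical shear. There $b^\eps=0$.

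\subsection{A condition on the interface}\label{sec:H}

For $e\in\R^d$ and $r>0$, let $\cN(e,r)$ be the set of all $x\in\Sigma$ such that $\sgn(e\cdot n)\in\{-1,0,1\}$ is not constant on $\Sigma\cap B_r(x)$. We shall use the condition
\begin{equation}\tag{H}
|\cN(e,r)|\le C_H\,r\qquad\text{for all }e\text{ and }r .
\end{equation}
It holds trivially for hyperplanes. It holds if the Gaussian curvature of $\Sigma$ does not vanish, because the Gauss map is then a local diffeomorphism.

It also holds for every real analytic $\Sigma$. Here we use a consequence of Ivanov's inequality \cite[Chapter 3]{YC}:
\begin{quote}
(I) A compact subanalytic subset of a fixed Euclidean ball, which has dimension at most $l$ and meets every affine subspace in at most $B$ components, can be covered by $CBr^{-l}$ balls of radius $r\le1$.
\end{quote}
Discard the components of $\Sigma$ on which $e\cdot n$ vanishes identically. The remaining zero set of $e\cdot n$ has dimension at most $d-2$, and for small $r$ the set $\cN(e,r)$ lies within distance $r$ of it. The number $B$ is bounded independently of $e$ by the uniform finiteness theorem for subanalytic families \cite{BM}. So (I) gives (H).

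\section{The effective behaviour at a general interface}\label{sec:results}

We first define the slip matrix for rational directions. Let $\det F>0$, let $m\in\Z^d$ be primitive, and put $n=m/|m|$ and $\nu=F^{-T}n/|F^{-T}n|$. Place a grain $F(k+Y_S)$ at every $k\in\Z^d$ with $k\cdot m<0$. For $\xi\perp\nu$ there is a unique solution $\tilde U$ of the homogeneous Stokes system that vanishes on the grains, is periodic under $F(\Z^d\cap m^\perp)$, and for which $\nabla(\tilde U-(y\cdot\nu)_+\xi)$ is square integrable over a period (Appendix~\ref{app:bl}).

Above the grains, the mean of $\tilde U$ over the planes orthogonal to $\nu$ is an affine function of the height. Let $\tilde\sL(F,n)\xi$ be the value of this affine function on the plane $F\{y\cdot m=-\frac12\}$, which lies halfway between the last occupied and the first empty lattice plane. Put $\tilde\sL\nu=0$. For $m=e_d$ this is, up to sign conventions, the boundary layer constant of \cite{JM00,Do}.

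\begin{prop}\label{prop:L}
The matrix $\tilde\sL$ is symmetric. For rational directions $n,n'$, matrices $F,F'$ in a compact set and $\theta=|n-n'|+|F-F'|\le\frac12$,
\[
|\tilde\sL(F,n)-\tilde\sL(F',n')|\le C\theta\log(1/\theta).
\]
\end{prop}

Hence $\tilde\sL$ extends by continuity to all unit vectors $n$. On $\tilde\Sigma$ we write $\tilde\sL$ for $\tilde\sL(F(x),n(x))$.

Let $\tilde u^0$ be the Stokes flow in $\tilde\Omega_1$ with force $\tilde f$ and no slip on $\partial\tilde\Omega_1$. Its normal derivative $\partial_\nu\tilde u^0$ is tangent to $\tilde\Sigma$. As in \cite{Do}, the effective flow is defined by
\begin{equation}\label{eq:eff}
\begin{gathered}
-\Delta\tilde u^\eff+\nabla\tilde p^\eff=\tilde f,\quad\dv\tilde u^\eff=0\quad\text{in }\tilde\Omega_1,\\
\tilde u^\eff=0\ \text{ on }\partial\tilde\Omega_1\setminus\tilde\Sigma,\qquad
\tilde u^\eff=\eps\tilde\sL\,\partial_\nu\tilde u^0\ \text{ on }\tilde\Sigma .
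\end{gathered}
\end{equation}
The corrected flow $\tilde u^{\rm cor}$ is the very weak solution of the same problem with
\begin{equation}\label{eq:cor}
\tilde u^{\rm cor}=(\eps\tilde\sL+\tilde b^\eps)\,\partial_\nu\tilde u^0\quad\text{on }\tilde\Sigma .
\end{equation}
In all statements $\eps$ is small, and the constants do not depend on $\eps$ or $z_0$.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(a)] If $\Sigma$ satisfies (H), then
\[
\|\tilde u^\eps-\tilde u^{\rm cor}\|_{L^2(\tilde\Omega_1)}\le C\eps^{3/2}.
\]
\item[(b)] Let $\Sigma$ be any smooth interface and let $\kappa,\eta>0$. If $\dist(\eps\Lambda,\Sigma)\ge\eps^\kappa$, then the same estimate holds with $C_{\kappa,\eta}\eps^{3/2-\eta}$ on the right.
\end{enumerate}
\end{thm}

The proviso in (b) excludes a set of shifts $z_0$ of measure $O(\eps^{\kappa-d})$, where $\kappa$ may be as large as we please.

For the uncorrected law, put $w=\eps+\dist(\cdot,\tilde\Sigma)$ and
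\[
\mathrm{Err}^\eps=\|\tilde u^\eps-\tilde u^\eff\|_{L^2(\tilde\Omega_1)}+\|w\nabla(\tilde u^\eps-\tilde u^\eff)\|_{L^2(\tilde\Omega_1)}+\inf_{c\in\R}\|w(\tilde p^\eps-\tilde p^\eff-c)\|_{L^2(\tilde\Omega_1\cap\tilde\Omega^\eps)} .
\]

\begin{thm}\label{thm:rates}
If $\Sigma$ satisfies (H), then $\mathrm{Err}^\eps\le C(\eps^{3/2}+\|b^\eps\|_{H^{-1/2}(\Sigma)})$. In particular:
\begin{enumerate}
\item[(a)] If $b^\eps=0$, then $\mathrm{Err}^\eps\le C\eps^{3/2}$.
\item[(b)] If the Gaussian curvature of $\Sigma$ does not vanish, then $\mathrm{Err}^\eps\le C\eps^{3/2}$ for $d\ge3$, and $\mathrm{Err}^\eps\le C\eps^{4/3}$ for $d=2$.
\item[(c)] If $n(x)\notin\R\Z^d$ for almost every $x\in\Sigma$, then $\mathrm{Err}^\eps=o(\eps)$.
\end{enumerate}
Conversely, $\|\tilde u^\eps-\tilde u^\eff\|_{L^2(\tilde\Omega_1)}\ge c\,\eps^{3/2}$ with some $c>0$ whenever $\partial_\nu\tilde u^0\not\equiv0$ on $\tilde\Sigma$.
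\end{thm}

In the plane, the rate $\eps^{3/2}$ fails already for a disc. Let $\Delta(R)=\#\{k\in\Z^2:|k|<R\}-\pi R^2$.

\begin{thm}\label{thm:disc}
Let $d=2$, $\psi=\mathrm{id}$, $\Lambda=\Z^2$, $\Omega=B_2$ and $D=B_1$. Let $f$ equal the unit angular vector $e_\theta$ in $\Omega_1$. Then the flow rates $M^\eps=\int_{\Omega_1}u^\eps\cdot e_\theta$ and $M^\eff=\int_{\Omega_1}u^\eff\cdot e_\theta$ satisfy
\[
M^\eps-M^\eff=-\tfrac{25}{81}\,\eps^2\Delta(1/\eps)+O(\eps^{3/2}).
\]
Consequently
\[
\limsup_{\eps\to0}\ \frac{M^\eps-M^\eff}{\eps^{3/2}(\log1/\eps)^{1/4}}>0 .
\]
The bound $M^\eps-M^\eff=O(\eps^{3/2-\eta})$ holds for all $\eta>0$ if and only if the Gauss circle conjecture, $\Delta(R)=O(R^{1/2+\eta})$ for all $\eta>0$, is true.
\end{thm}

We add some comments on these results.
\begin{itemize}
\item A bound $\mathrm{Err}^\eps\le C\eps^{3/2}$ contains all estimates of \cite[Theorem 3.1]{Do}. Interpolation gives $O(\eps)$ for the velocity error in $H^{1/2}$. The inequalities $\|w^{-1}\|_{L^2}\le C\eps^{-1/2}$ and $w^{1/2}\le\eps^{-1/2}w$ give $O(\eps)$ for the gradient and pressure errors, both in $L^1$ and in $L^2$ with the weight $\dist(\cdot,\tilde\Sigma)^{1/2}$.
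\item The slip matrix depends on the interface only through its normal. Theorem~\ref{thm:rates}(c) applies to every connected analytic interface other than a rational hyperplane.
\item No other choice of slip matrix restores the rate $\eps^{3/2}$ for the disc, since an error $o(\eps)$ already determines the term of order $\eps$.
\item We do not claim that the exponent $4/3$ for $d=2$ is optimal. Raising it to $3/2-\eta$ for all $\eta>0$ would settle the circle problem; see \cite{CGZZ} for recent progress on the latter. We also do not treat the pressure jump or the Darcy flow inside the body.
\end{itemize}

\section{Derivation of the slip law}

We work in reference coordinates and argue by duality. Standard facts about the Stokes system (regularity in smooth domains, Ne\v cas' inequality and Bogovskii's operator) can be found in \cite{Ga}. The estimates on the pore scale are proved in the appendices.

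\subsection{Removing the forces}

Fix $h\in L^2(\Omega_1)^d$ of norm at most $1$, extended by zero. Call $A\subset\Lambda$ \emph{admissible} if
\[
\{k:\rho(\eps k)<-d\eps\}\subset A\subset\{k:\rho(\eps k)<d\eps\}.
\]
Let $u_A,v_A\in V_A$ be the flows with forces $f$ and $h$, and put $J(A)=\int h\cdot u_A$. Let $u^0,v^0$ be the corresponding no-slip flows in $\Omega_1$, extended by zero. Define on $\Sigma$
\[
g=|F^{-T}n|F^T(\partial_\nu\tilde u^0)\circ\psi,\qquad g_h=|F^{-T}n|F^T(\partial_\nu\tilde v^0)\circ\psi .
\]
Then $g$ is smooth, and $\|v^0\|_{H^2(\Omega_1)}+\|g_h\|_{H^{1/2}(\Sigma)}\le C$. We also need the symmetric matrices
\begin{equation}\label{eq:CL}
\sC=\frac{\det F}{|F^{-T}n|^2}F^{-1}(I-\nu\otimes\nu)F^{-T},\qquad
\sL=\frac{\det F}{|F^{-T}n|}F^{-1}\tilde\sL F^{-T}.
\end{equation}
They are chosen so that $\partial_nu^0=\sC g$, and so that the duality formula defining $\tilde u^{\rm cor}$,
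\[
\int\tilde h\cdot(\tilde u^{\rm cor}-\tilde u^0)=\int_{\tilde\Sigma}(\eps\tilde\sL+\tilde b^\eps)\partial_\nu\tilde u^0\cdot\partial_\nu\tilde v^0,
\]
has the right-hand side $\int_\Sigma(\eps\sL+b^\eps\sC)g\cdot g_h$. Theorem~\ref{thm:main}(a) is therefore the statement
\begin{equation}\label{eq:goal}
J(A^\eps)=\int h\cdot u^0+\int_\Sigma(\eps\sL+b^\eps\sC)g\cdot g_h+O(\eps^{3/2}),
\end{equation}
uniformly in $h$.

Let $V_*$ be the space $V_A$ for the smallest admissible set. Poincar\'e's inequality in each cell gives
\begin{equation}\label{eq:poin}
\|\phi\|_{L^2(\{\rho<10d\eps\})}\le C\eps\|\nabla\phi\|_{L^2},\qquad\phi\in V_* .
\end{equation}
Fix $\vartheta\in C_c^\infty(4d,4d+1)$ with $\vartheta\ge0$ and $\int\vartheta=1$. Put $\Theta(t)=\int\vartheta(s)(t-s)_+ds$ and
\[
\Gamma_h=\eps^{-1}\vartheta(\rho/\eps)\,g_h\circ\Pi .
\]
The first lemma replaces the force $h$ by this thin layer of forces, which lies above all grains.

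\begin{lem}\label{lem:forces}
For each $z\in Y$ there is a solenoidal field $v^*_z\in H^1_0(\Omega)^d$, vanishing where $\rho<3d\eps$, such that
\begin{equation}\label{eq:star}
\Bigl|\int h\cdot\phi-a(v_z^*,\phi)-\int\Gamma_h(x)\cdot\phi(x-\eps z)\,dx\Bigr|\le C\eps\|\nabla\phi\|_{L^2},\qquad\phi\in V_* .
\end{equation}
The same holds for $f$ and $g$, with a field $u_z^*$. For $|\rho|\le10d\eps$,
\begin{equation}\label{eq:ustar}
u_0^*=\eps\,\Theta(\rho/\eps)(\sC g)\circ\Pi+O(\eps^2).
\end{equation}
Moreover, $\|\nabla(u_A-u^0)\|_{L^2}\le C\eps^{1/2}$ for every admissible $A$.
\end{lem}

\begin{proof}
Extend the pressure of $v^0$ to a function $q\in H^1(\Omega)$. For every solenoidal $\phi\in H_0^1(\Omega)^d$, Green's formula gives
\begin{equation}\label{eq:green}
\int h\cdot\phi=a(v^0,\phi)+\int_\Sigma g_h\cdot\phi+\int_{\Omega_2}(h-\nabla q)\cdot\phi .
\end{equation}
For $t\in(4d,4d+1)$, let $\Phi(x)=x+\eps\zeta(x)(t\,n(\Pi x)-z)$, where $\zeta$ is a fixed cutoff equal to $1$ near $\Sigma$. Let $\Phi^*$ and $\Phi_*$ be the Piola pull-back and push-forward by this diffeomorphism. We insert $\Phi^*\phi$ in \eqref{eq:green}.

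Since $\|\Phi-\mathrm{id}\|_{C^2}\le C\eps$, each of the following changes costs at most $C\eps\|\nabla\phi\|_{L^2}$:
\begin{itemize}
\item replacing $\Phi^*\phi$ by $\phi$ on the left-hand side;
\item replacing $a(v^0,\Phi^*\phi)$ by $a(\Phi_*v^0,\phi)$;
\item replacing $\Phi^*\phi$ by $\phi\circ\Phi$ in the surface integral;
\item dropping the last integral, by \eqref{eq:poin}.
\end{itemize}
Now integrate against $\vartheta(t)\,dt$ and put $v_z^*=\int\vartheta(t)\Phi_*v^0\,dt$. The Jacobian of the normal coordinates is $1+O(\eps)$, so \eqref{eq:star} follows.

Taylor's formula for $u^0$ gives \eqref{eq:ustar} and $\|\nabla(u_0^*-u^0)\|_{L^2}\le C\eps^{1/2}$. Finally, $\|\Gamma_f\|_{L^2}\le C\eps^{-1/2}$. Hence \eqref{eq:star} for $f$ with $\phi=u_A-u_0^*$, together with \eqref{eq:poin}, gives $\|\nabla(u_A-u_0^*)\|_{L^2}\le C\eps^{1/2}$.
\end{proof}

\subsection{Local structure of the flow}

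By the Riesz theorem, the functional in \eqref{eq:star} for $z=0$ equals $\int T_h:\nabla\phi$, where $\|T_h\|_{L^2}\le C\eps$. The field $T_h$ does not depend on $A$. For $x\in\Sigma$, let $\bar g_h(x)$ be the mean of $g_h$ over $\Sigma\cap B_\eps(x)$, and put
\[
\cO_h(x)=\sum_r\Bigl[\frac1r\Bigl(\fint_{\Sigma\cap B_{\eps r}(x)}|g_h-\bar g_h(x)|^2\Bigr)^{1/2}+\Bigl(\fint_{B_{\eps r}(x)}|T_h|^2\Bigr)^{1/2}\Bigr].
\]
The sum runs over dyadic $r$ with $1\le r\le C/\eps$. We define $\cO_f$ in the same way.

A family of points $x_i\in\Sigma$ is \emph{sparse} if each ball of radius $\eps$ contains a bounded number of them. For such a family we write $\sum^*=\eps^{d-1}\sum_i$. The Slobodeckij form of the $H^{1/2}$ norm and the bounded overlap of the balls give
\[
\ssum\fint_{\Sigma\cap B_{\eps r}(x_i)}|g_h-\bar g_h(x_i)|^2\le C\eps r,\qquad
\ssum\fint_{B_{\eps r}(x_i)}|T_h|^2\le\frac{C\|T_h\|_{L^2}^2}{\eps r}\le\frac{C\eps}r .
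\]
We sum over $r$ and use the embedding $H^{1/2}(\Sigma)\subset L^p(\Sigma)$ for some $p>2$. This yields
\begin{equation}\label{eq:osc}
\ssum(\cO_h^2+\cO_f^2)(x_i)\le C\eps,\qquad\ssum|\bar g_h(x_i)|^p\le C .
\end{equation}

We next compare the flow with the periodic boundary layer function $\beta[\gamma]$ of Appendix~\ref{app:bl}. Write $\|v\|_{y}=\|v\|_{H^1(B_{10d}(y))}$ and $\langle y\rangle=1+|y|$. Let $R=c\,\eps^{-1/2}$ with a small constant $c$.

\begin{lem}\label{lem:local}
Let $A$ be admissible, $x\in\Sigma$ and $y_0=x/\eps$. Let $n'$ be a rational direction with $|n'-n(x)|\le\eps$, and let $A'=\{k:(k-y_0)\cdot n'<s\}$ with $|s|\le d$. Let $\beta$ be the boundary layer function for $F(x)$, $A'$ and the plane through $y_0$ normal to $n'$. Then
\[
\bigl\|\eps^{-1}(v_A-v_0^*)(\eps\,\cdot)-\beta[\bar g_h(x)]\bigr\|_{y_0}\le C|\bar g_h(x)|(\eps^{1/2}+\fd)+C\cO_h(x),
\]
where
\begin{equation}\label{eq:d}
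\fd=\sum_{k\in A\triangle A',\ |k-y_0|\le8R}\langle k-y_0\rangle^{-d}\le C .
\end{equation}
The same holds for $u_A-u_0^*$, with $g(x)$ and $\cO_f$ in place of $\bar g_h(x)$ and $\cO_h$.
\end{lem}

\begin{proof}
Let $\ell$ be a functional of norm at most $1$ for $\|\cdot\|_{y_0}$, and let $G$ be its Green function (Corollary~\ref{cor:green}). Put $\varrho(y)=\rho(\eps y)/\eps$ and $\gamma=\bar g_h(x)$. Testing the equation of $v_A-v_0^*$ with $G$ gives
\[
\ell\bigl(\eps^{-1}(v_A-v_0^*)(\eps\,\cdot)\bigr)=\int\vartheta(\varrho)\,g_h(\Pi\eps y)\cdot G\,dy+\int T_h(\eps y):\nabla G\,dy .
\]
Split both integrals into dyadic annuli and use \eqref{eq:decay}. The right-hand side then differs from $\int\vartheta(\varrho)\gamma\cdot G$ by at most $C\cO_h(x)$.

On $B_r(y_0)$ we have $|\varrho-(y-y_0)\cdot n'|\le C\eps r^2$. So Lemma~\ref{lem:compare} applies and bounds the difference between $\int\vartheta(\varrho)\gamma\cdot G$ and $\ell(\beta[\gamma])$ by $C|\gamma|(R^{-1}+\eps R+\fd)$. The sum $\fd$ is bounded because its sites lie within a bounded distance of a hyperplane. For $f$, we also use $\bar g(x)=g(x)+O(\eps)$.
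\end{proof}

\subsection{Averaging over the position of the cut}

For $z\in Y$ let $A_z=\{k\in\Lambda:\eps(k+z)\in D\}$. These sets are admissible, and $A_0=A^\eps$. On average over $z$, the uncorrected law holds for every smooth interface.

\begin{prop}\label{prop:mean}
$\displaystyle\int_YJ(A_z)\,dz=\int h\cdot u^0+\eps\int_\Sigma\sL g\cdot g_h+O(\eps^{3/2})$.
\end{prop}

\begin{proof}
Take $\phi=u_{A_z}-u^0$ in \eqref{eq:star}. We have $a(v_z^*,\phi)=0$, because $v_z^*$ is a test function for both $u_{A_z}$ and $u^0$. Also $\|\nabla\phi\|_{L^2}\le C\eps^{1/2}$. Hence
\[
\int_YJ(A_z)\,dz-\int h\cdot u^0=\int\Gamma_h\cdot\bar u+O(\eps^{3/2}),\qquad \bar u(x)=\int_Y(u_{A_z}-u^0)(x-\eps z)\,dz .
\]
Let $N^\eps=\{4d\eps<\rho<(4d+1)\eps\}$. Since $\Gamma_h$ is supported in $N^\eps$ and $\|\Gamma_h\|_{L^2}\le C\eps^{-1/2}$, it suffices to prove
\begin{equation}\label{eq:ubar}
\|\bar u-\eps(\sL g)\circ\Pi\|_{L^2(N^\eps)}\le C\eps^2 .
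\end{equation}

Cover $N^\eps$ by balls $B_{8d\eps}(x)$ whose centres form a sparse family on $\Sigma$. For one such $x$, fix $n'$ as in Lemma~\ref{lem:local} and take $A'=\{k:(k+z-y_0)\cdot n'<0\}$. Averaging over $z$ turns the sum \eqref{eq:d} into an integral over the region between $\Sigma/\eps$ and the plane. Therefore
\[
\int_Y\fd\,dz\le C\int_{\{y'\in\R^{d-1}:\,|y'|\le9R\}}\eps\langle y'\rangle^{2-d}\,dy'\le C\eps^{1/2}.
\]
By Lemma~\ref{lem:local}, \eqref{eq:ustar} and \eqref{eq:U}, the field $y\mapsto\eps^{-1}u_{A_z}(\eps(y-z))$ differs from the shear flow $U_z[g(x)]$ of \eqref{eq:avg} by at most $C(\eps^{1/2}+\fd+\cO_f(x))$ in $L^2(B_{8d}(y_0))$. On the part of this ball in $N^\eps/\eps$, formula \eqref{eq:avg}, Proposition~\ref{prop:L} and Taylor's formula give
\begin{align*}
\int_YU_z[g(x)](y)\,dz&=\bigl(\sL+(y-y_0)\cdot n'\,\sC\bigr)g(x)+O(\eps^{1/2}),\\
\int_Y\eps^{-1}u^0(\eps(y-z))\,dz&=(y-y_0)\cdot n'\,\sC g(x)+O(\eps),
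\end{align*}
with $\sL$ and $\sC$ evaluated at $x$. So the ball contributes at most $C\eps^{d+2}(\eps+\cO_f(x)^2)$ to the square of the norm in \eqref{eq:ubar}. Summation with \eqref{eq:osc} completes the proof.
\end{proof}

\subsection{Moving the cut one grain at a time}

Put $\varphi=\sC g\cdot g_h$, and let $\varphi_k$ be the mean of $\varphi\circ\Pi$ over the cell $\eps(k+Y)$.

\begin{prop}\label{prop:move}
If (H) holds with $C_H\ge1$, then for every $z\in Y$
\begin{equation}\label{eq:move}
\Bigl|J(A_0)-J(A_z)-\eps^d\sum_k(1_{A_z}-1_{A_0})(k)\,\varphi_k\Bigr|\le C\,C_H\,\eps^{3/2}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: one grain.} Let $A^-$ and $A^+=A^-\cup\{k\}$ be admissible, with $k\notin A^-$. Let $E_k$ be the operator \eqref{eq:E}, rescaled to the cell $\eps(k+Y)$. Then $v_{A^-}-E_kv_{A^-}\in V_{A^+}$, and we test the equation of $u_{A^+}$ with this field. Since $\int f\cdot v_{A^-}=J(A^-)$ and $a(u_{A^+},v_{A^-})=J(A^+)$, we obtain
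\begin{equation}\label{eq:one}
J(A^-)-J(A^+)=\int f\cdot E_kv_{A^-}-a(u_{A^+},E_kv_{A^-}).
\end{equation}
The right-hand side involves only the cell of $k$.

\emph{Step 2: the order.} For each $k\in A_0\triangle A_z$, choose $t_k\in[0,1]$ such that $x_k=\eps(k+t_kz)\in\Sigma$. The points $x_k$ are sparse. We pass from $A_0$ to $A_z$ by changing these sites in the order of increasing $t_k$, breaking ties by the lexicographic order $\prec$. All intermediate sets are admissible. Let $A_k^-$ and $A_k^+$ be the two sets, without and with $k$, that occur at the step of $k$.

Call $j\in\Z^d\setminus\{0\}$ \emph{good for $k$} if
\[
x_k\notin\cN(j,r_j)\cup\cN(z,r_j),\qquad r_j=2d\eps|j| .
\]
On the cylinder, we take $\prec$ in a fundamental domain whose faces are transversal to $\Sigma$, and we require in addition that $B_{r_j}(x_k)$ does not meet a face. By (H) and sparseness, for each fixed $j$,
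\begin{equation}\label{eq:bad}
\eps^{d-1}\#\{k:j\text{ is not good for }k\}\le CC_H\eps|j| .
\end{equation}

Let $\sigma_k=\sgn(z\cdot n(x_k))$. We claim that, if $j$ is good for $k$,
\begin{equation}\label{eq:order}
k+j\in A_k^\pm\iff j\cdot n(x_k)<0,\ \text{ or }\ j\cdot n(x_k)=0\text{ and }\sigma_kj\succ0 .
\end{equation}
Suppose that $\sgn(e\cdot n)$ is constant on the part of $\Sigma$ in a ball. If it is nonzero, a segment of direction $e$ in that ball meets $\Sigma$ at most once, and crosses it in a prescribed sense. If it is zero, a segment that meets $\Sigma$ lies in $\Sigma$. For $e=j$ this gives
\[
\sgn\rho(x_k+\eps j)=\sgn(j\cdot n(x_k)).
\]
For $e=z$ it shows that $\sigma_k\ne0$, because $k$ changes its status. It also shows that the path $t\mapsto\eps(k+j+tz)$ meets $\Sigma$ at most once, in the same sense as the path of $k$.

So if $\rho(x_k+\eps j)\ne0$, the site $k+j$ is occupied at the step of $k$ exactly when $x_k+\eps j\in D$. If $\rho(x_k+\eps j)=0$, then $k+j$ undergoes the same change as $k$, with $t_{k+j}=t_k$, and it does so before $k$ exactly when $j\prec0$. This proves \eqref{eq:order}.

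\emph{Step 3: the periodic model.} Choose a rational direction $n'$ with $|n'-n(x_k)|\le\eps/2$ such that, for $0<|j|\le9R$, we have $j\cdot n'\ne0$, and $j\cdot n'<0$ exactly when the right-hand side of \eqref{eq:order} holds. To find it, add $-\sigma_k(se_1+s^2e_2+\dots+s^de_d)$ to $n(x_k)$ with a small $s>0$, and then perturb to a rational direction. (If $\sigma_k=0$, no $j$ is good, and we use $\sigma_k=1$ here.)

Apply Lemma~\ref{lem:local} at $x_k$ twice: to $v_{A_k^-}$ with $A'=k+\{j:j\cdot n'<0\}$, and to $u_{A_k^+}$ with $A'=k+\{j:j\cdot n'\le0\}$. Both give the same sum $\fd=\fd_k$, to which only sites $k+j$ with $j$ not good contribute.

The fields $u_0^*$ and $v_0^*$ vanish on the cell of $k$. On this cell, freezing the coefficients of $a$ and dropping the term with $f$ in \eqref{eq:one} cause relative errors $O(\eps)$. The identity \eqref{eq:kink} evaluates what is left as $\sC g(x_k)\cdot\bar g_h(x_k)$, up to another relative error $O(\eps)$. This number differs from $\varphi_k$ by at most $C(\eps|\bar g_h|+\cO_h)(x_k)$. Altogether,
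\[
\bigl|\eps^{-d}(J(A_k^-)-J(A_k^+))-\varphi_k\bigr|\le C(\eps^{1/2}+\fd_k+\cO_f)|\bar g_h|+C(1+\cO_f)\cO_h ,
\]
where the functions on the right are evaluated at $x_k$.

\emph{Step 4: summation.} In view of \eqref{eq:osc}, it remains to show that $\sum^*\fd_k|\bar g_h(x_k)|\le CC_H\eps^{1/2}$. For dyadic $r\le9R$, let $\fd_{k,r}$ be the part of $\fd_k$ that comes from $r\le|j|<2r$. The sites in question lie within a bounded distance of a hyperplane, so $\fd_{k,r}\le C/r$. By \eqref{eq:bad},
\[
\ssum\fd_{k,r}\le Cr^{-d}\sum_{r\le|j|<2r}C_H\eps|j|\le CC_H\eps r .
\]
Let $p'<2$ be the exponent dual to $p$. H\"older's inequality and \eqref{eq:osc} give
\[
\ssum\fd_{k,r}|\bar g_h(x_k)|\le C\bigl(r^{1-p'}C_H\eps r\bigr)^{1/p'}\le CC_H\eps^{1/p'}r^{2/p'-1}.
\]
The exponent of $r$ is positive, so the sum over dyadic $r\le9R$ is at most $CC_H\eps^{1/2}$.
\end{proof}

\subsection{Proofs of the theorems}

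\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Integrate \eqref{eq:move} over $z\in Y$. Since $\eps^d\int_Y1_{A_z}(k)\,dz=|D\cap\eps(k+Y)|$,
\[
J(A_0)-\int_YJ(A_z)\,dz=\sum_k\varphi_k\int_{\eps(k+Y)}(1_D-1_{D^\eps})+O(\eps^{3/2}).
\]
Only cells that meet $\Sigma$ contribute. On such a cell, the mean of $|\varphi\circ\Pi-\varphi_k|$ is at most $C(\eps|\bar g_h|+\cO_h)(\Pi\eps k)$. By \eqref{eq:osc}, the sum therefore equals
\[
\int(1_D-1_{D^\eps})\,\varphi\circ\Pi+O(\eps^{3/2})=\int_\Sigma b^\eps\varphi+O(\eps^{3/2}).
\]
Together with Proposition~\ref{prop:mean}, this is \eqref{eq:goal}.

(b) We may assume $\kappa\ge d+2$. Regard a neighbourhood of $\Sigma$ as part of a flat torus, and extend $\rho$ from there to a smooth function on the torus. Let $\rho'$ be its Fourier sum of degree $m=\lceil\eps^{-\eta/2d}\rceil$. By smoothness, $\|\rho-\rho'\|_{C^3}\le C\eps^{\kappa+1}$ near $\Sigma$. So the zero set of $\rho'$ near $\Sigma$ is an analytic hypersurface $\Sigma'$, which is $O(\eps^{\kappa+1})$-close to $\Sigma$ in $C^2$.

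Embed the torus in $\R^{2d}$ by sines and cosines. Then $\{\rho'=e\cdot\nabla\rho'=0\}$ is an algebraic set defined by equations of degree $O(m)$. By Milnor's bound \cite{Mi}, it meets every affine subspace in at most $Cm^{2d}$ components. As in Section~\ref{sec:H}, (I) shows that $\Sigma'$ satisfies (H) with $C_H\le C\eps^{-\eta}$.

The sets $A_z$ formed with $\Sigma'$ agree with those formed with $\Sigma$ for $z=0$, by hypothesis. They also agree for all $z$ outside a set of measure $O(\eps^{\kappa+1-d})$. For these $z$, repeat the proof of Proposition~\ref{prop:move} with the times $t_k$, the points $x_k$ and the normals taken from $\Sigma'$, and apply Lemma~\ref{lem:local} at $\Pi x_k$. This gives \eqref{eq:move} with $C\eps^{3/2-\eta}$ on the right. For the other $z$, the left-hand side of \eqref{eq:move} is bounded. Now conclude as in (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
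Put $e=\tilde u^\eps-\tilde u^\eff$ and $q=\tilde p^\eps-\tilde p^\eff$. By \eqref{eq:goal} and $\|g_h\|_{H^{1/2}}\le C$,
\[
\|e\|_{L^2(\tilde\Omega_1)}\le C(\eps^{3/2}+\|b^\eps\|_{H^{-1/2}(\Sigma)}).
\]
By Proposition~\ref{prop:L}, $\tilde\sL\partial_\nu\tilde u^0\in H^{1/2}(\tilde\Sigma)$. So the effective flow differs from the no-slip flow by $O(\eps)$ in $H^1\times L^2$, and Lemma~\ref{lem:forces} gives $\|\nabla e\|_{L^2}\le C\eps^{1/2}$.

Let $\Omega'=\tilde\Omega_1\cap\{w>C_1\eps\}$ with $C_1$ large. On balls of radius comparable to $w$ centred in $\Omega'$, the pair $(e,q)$ solves the homogeneous Stokes system, and $e=0$ on the outer wall. Local regularity and Hardy's inequality give, for some constant $c$,
\[
\|w\nabla e\|_{L^2(\Omega')}+\|w^2\nabla q\|_{L^2(\Omega')}\le C\|e\|_{L^2},\qquad
\|w(q-c)\|_{L^2(\Omega')}\le C\|w^2\nabla q\|_{L^2(\Omega')}.
\]
In the remaining layer $w\le C_1\eps$, so $\|w\nabla e\|_{L^2}\le C\eps^{3/2}$ there. On any layer of width $O(\eps)$ along $\tilde\Sigma$, the $L^2$ norms of $\nabla\tilde u^\eps$ and $\tilde p^\eff$ are $O(\eps^{1/2})$. Apply Ne\v cas' inequality to $\tilde p^\eps$ on blocks of boundedly many cells that reach into $\Omega'$. It bounds the $L^2$ norm of $q-c$ in the layer by $C(\eps^{1/2}+\eps^{-1}\|e\|_{L^2})$. This proves the estimate for $\mathrm{Err}^\eps$. Parts (b) and (c) follow from Proposition~\ref{prop:lattice}.

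For the lower bound, suppose that $\|e\|_{L^2}=o(\eps^{3/2})$ along a sequence. Choose a sparse family of at least $c\eps^{1-d}$ points of $\Sigma$ at which $|g|\ge c>0$. Recall that $\|\nabla(u^\eps-u^0)\|_{L^2}^2\le C\eps$ and $\|\nabla(u^\eff-u^0)\|_{L^2}^2\le C\eps^2$. Averaging over the family, we find points $x$ such that the fields $\eps^{-1}u^\eps(x+\eps\,\cdot)$ are bounded in $H^1(B_{10d})$, and a subsequence converges on a ball above the grains to a nonconstant affine shear flow.

The weak limit solves a homogeneous Stokes system with constant coefficients outside the limiting grains, and it vanishes on them. By analyticity, it equals the affine field in the adjoining connected fluid region. But a nonconstant affine field cannot vanish on the whole boundary of a grain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Here $u^0=\bigl(-\frac{r^2}3+\frac{7r}9-\frac4{9r}\bigr)e_\theta$ with $r=|x|$, so $\partial_nu^0=\frac59e_\theta$ on $\Sigma$. Apply \eqref{eq:goal} to a multiple of $h=e_\theta1_{\Omega_1}$, for which $v^0=u^0$. This gives
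\[
M^\eps-M^\eff=\frac{25}{81}\int_\Sigma b^\eps+O(\eps^{3/2}).
\]
Moreover $\int_\Sigma b^\eps=|D|-|D^\eps|+O(\eps^2)=-\eps^2\Delta(1/\eps)+O(\eps^2)$. This proves the formula and the stated equivalence. The assertion on the upper limit follows from Hardy's theorem \cite{Ha} that $\liminf_{R\to\infty}\Delta(R)R^{-1/2}(\log R)^{-1/4}<0$.
\end{proof}

\appendix

\section{Decay estimates on the pore scale}\label{app:decay}

\subsection{Curved and flat media}

We use the variable $y=x/\eps$. A \emph{medium} consists of a domain, a hypersurface $S$ with signed distance $\varrho$, a form $a$, and a set $A$ of sites in a translate of $\Z^d$. The set $A$ contains all sites with $\varrho<-d$ and none with $\varrho\ge d$. We consider two kinds of media.
\begin{itemize}
\item A \emph{curved} medium has the domain $\Omega/\eps$, the surface $S=\Sigma/\eps$ and the rescaled form $a$.
\item A \emph{flat} medium has the domain $\R^d$, a hyperplane $S$ and the form $a_F$, with $F$ in a fixed compact set. In this case we put $\eps=0$.
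\end{itemize}
All constants are uniform in the medium.

Let $V$ be the space of solenoidal fields with square integrable gradient that vanish on the grains and on the outer boundary. The form $a$ is coercive on $V$. A \emph{solution} in an open set is a solenoidal $H^1$ field that vanishes on the grains and satisfies $a(u,\phi)=0$ for all $\phi\in V$ supported in that set. It has a pressure $p$, and norms of pressures are taken over the fluid region.

Balls $B_r$ are centred at a point of $S$, which we take as the origin. We assume $r\le r_*=c_*/\eps$ with a small constant $c_*$. If $F$ is frozen at the centre, the integrand of $a-a_F$ is bounded in $B_r$ by
\begin{equation}\label{eq:freeze}
C\eps r\,(|\nabla u|+|u|/r)(|\nabla\phi|+|\phi|/r).
\end{equation}

\begin{lem}\label{lem:press}
Let $r_0\le r\le r_*$ with $r_0$ large. Let $O$ be $B_r$ or $B_{5r/4}\setminus B_r$, and let $O'$ be its $r/8$-neighbourhood. Put $O^+=O\cap\{\varrho>3d\}$ and $O^-=O\setminus O^+$. If $v$ vanishes on the grains in $O'$, then
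\begin{equation}\label{eq:P1}
r^{-1}\|v\|_{L^2(O)}+\|v\|_{L^2(O^-)}\le C\|\nabla v\|_{L^2(O')}.
\end{equation}
Let $u$ be a solution in $O'$. Let $P$ be the multilinear interpolation of the cell means of its pressure $p$, and let $c$ be the mean of $p$ over $O^+$. Then
\begin{equation}\label{eq:P2}
\|\nabla P\|_{L^2(O)}+\|p-P\|_{L^2(O)}+\|p-c\|_{L^2(O^+)}+r^{-1}\|p-c\|_{L^2(O)}\le C\|\nabla u\|_{L^2(O')}.
\end{equation}
In particular,
\begin{equation}\label{eq:P3}
\int_O|p-c|\,|v|\le Cr\|\nabla u\|_{L^2(O')}\|\nabla v\|_{L^2(O')}.
\end{equation}
\end{lem}

\begin{proof}
Every point of $O^-$ is within a bounded distance of a grain. So \eqref{eq:P1} follows from Poincar\'e's inequality, used first on unit scale and then on $O$.

Ne\v cas' inequality on the fluid parts of blocks of $3^d$ cells bounds the first two terms of \eqref{eq:P2}. The set $O^+/r$ is a uniformly Lipschitz domain without grains, so the same inequality bounds the third term. The lower-order terms of $a$ are controlled by Poincar\'e's inequality and $\eps r\le1$. Poincar\'e's inequality for $P-c$ then bounds the fourth term. For \eqref{eq:P3}, treat $O^+$ and $O^-$ separately.
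\end{proof}

\subsection{The Lipschitz estimate}

\begin{prop}\label{prop:lip}
Let $u$ be a solution in $B_{r_1}$, where $r_1\le r_*$. Put $\cE(r)=(\fint_{B_r}|\nabla u|^2)^{1/2}$. Then $\cE(r)\le C\cE(r_1)$ for $1\le r\le r_1$.
\end{prop}

\begin{proof}
It suffices to consider $r_0\le r\le r_1/2$. Freeze $F$ and $n$ at the centre. Put $\omega=\omega(r)=C_0(r^{-1}+\eps r)$. Here $C_0$ is so large that, within $B_{2r}$, the set $\{y\cdot n>\omega r\}$ lies in $\{\varrho>3d\}$ and all cells meeting $\{y\cdot n<-\omega r\}$ are occupied. The number $\omega$ is small if $r_0$ is large and $c_*$ is small.

Let $c_r$ be the constant of Lemma~\ref{lem:press} for $B_r$. We study the pair $W_r=(u,P-c_r)$. Its first component is small in the porous half of the ball, and its second component is small in the free half.

\emph{Step 1: Darcy's equation for $P$.} Let $(w^i,\pi^i)$ be the usual cell solutions. Thus $w^i$ is periodic, solenoidal and zero on all grains, and
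\[
a_F(w^i,\phi)-\int\pi^i\dv\phi=\int e_i\cdot\phi
\]
for compactly supported $\phi$ vanishing on the grains. The matrix $K$ with $Ke_i=\int_Yw^i$ is symmetric and positive definite. We have $w^i=Ke_i+\dv\sigma^i$ with periodic skew-symmetric matrices $\sigma^i$. The functions $w^i,\nabla w^i,\pi^i,\sigma^i$ are bounded.

Let $\varphi\in C_c^\infty(B_r\cap\{y\cdot n<-\omega r\})$ and $\phi=w^i\partial_i\varphi$, with summation over $i$. Write $\approx$ for equality up to
\[
C\|\nabla u\|_{L^2(B_{2r})}\bigl(\|\nabla^2\varphi\|_{L^2}+\eps r\|\nabla\varphi\|_{L^2}\bigr).
\]
By \eqref{eq:freeze}, Lemma~\ref{lem:press} and the skew-symmetry of $\sigma^i$,
\begin{align*}
a(u,\phi)&\approx a_F(w^i,u\,\partial_i\varphi)\approx\int u\cdot\nabla\varphi=0,\\
a(u,\phi)&=\int p\,w^i\cdot\nabla\partial_i\varphi\approx\int P\,w^i\cdot\nabla\partial_i\varphi\approx-\int K\nabla P\cdot\nabla\varphi .
\end{align*}
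Hence $\int K\nabla P\cdot\nabla\varphi\approx0$.

\emph{Step 2: approximation.} Call $(\bar u,\bar P)$ a \emph{limit pair} in a ball if $\bar u$ solves the Stokes system of $a_F$ in the upper half, $\dv(K\nabla\bar P)=0$ in the lower half, and both vanish on $\{y\cdot n=0\}$. Each is extended by zero to the other half. We claim that some limit pair $\bar W$ in $B_{r/2}$ satisfies
\begin{equation}\label{eq:approx}
r^{-1}\Bigl(\fint_{B_{r/2}}|W_r-\bar W|^2\Bigr)^{1/2}\le C\omega^{1/2}\cE(2r).
\end{equation}

For this step, let $(u,P)$ denote the rescaled pair $W_r(r\,\cdot)/(r\cE(2r))$. By Lemma~\ref{lem:press} it is bounded in $H^1(B_1)$. The $L^2$ norms of $u$ on $\{y\cdot n<-\omega\}$ and of $P$ on $\{y\cdot n>\omega\}$ are $O(\omega)$. Integrating in the direction $n$, we see that within $B_{3/4}$ the following are $O(\omega^{1/2})$ in $L^2$: both traces on $\{y\cdot n=0\}$, the field $u$ on the lower half, and $P$ on the upper half.

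Fix smooth domains $O_+$ and $O_-$ that lie between the upper, respectively lower, halves of $B_{2/3}$ and $B_{3/4}$. For solenoidal $\phi\in H^2\cap H_0^1(O_+)$ and for $\varphi\in H^2\cap H^1_0(O_-)$ we have
\begin{equation}\label{eq:almost}
|a_F(u,\phi)|\le C\omega^{1/2}\|\phi\|_{H^2},\qquad\Bigl|\int K\nabla P\cdot\nabla\varphi\Bigr|\le C\omega^{1/2}\|\varphi\|_{H^2}.
\end{equation}
To see this, extend the test function by zero, translate it by $3\omega$ away from the plane, and mollify it on the scale $\omega$. Relative to the original $H^2$ norm, this changes the gradient by $O(\omega^{1/2})$ in $L^2$ and produces a function of $H^2$ norm $O(\omega^{-1/2})$. For the new test functions, \eqref{eq:freeze} and Step 1 give the bounds $C\omega\|\cdot\|_{H^1}$ and $C\omega\|\cdot\|_{H^2}$. This proves \eqref{eq:almost}.

Let $\zeta$ be a cutoff supported in the flat part of $\partial O_\pm$ and equal to $1$ on its intersection with $B_{1/2}$. Let $\bar P$ solve the limit equation in $O_-$ with boundary values $(1-\zeta)P$. Define $\bar u$ in $O_+$ likewise, after restoring zero total flux by an $O(\omega^{1/2})$ multiple of a fixed field supported in the curved part of $\partial O_+$. The differences $u-\bar u$ and $P-\bar P$ satisfy \eqref{eq:almost}, and their boundary values are $O(\omega^{1/2})$ in $L^2$. Testing with the $H^2$ solutions of the dual Dirichlet problems shows that they are $O(\omega^{1/2})$ in $L^2(O_\pm)$. This proves \eqref{eq:approx}.

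\emph{Step 3: iteration.} The linear limit pairs are $\Xi=(\xi(y\cdot n)_+,\lambda(y\cdot n)_-)$ with $\xi\perp n$ and $\lambda\in\R$. Put
\[
\mathcal H(r)=\inf_\Xi\frac1r\Bigl(\fint_{B_r}|W_r-\Xi|^2\Bigr)^{1/2},\qquad
\mathcal W(r)=\frac1r\Bigl(\fint_{B_r}|W_r|^2\Bigr)^{1/2},\qquad
\cE^*=\max_{r_0\le r\le r_1}\cE(r).
\]
Limit pairs satisfy $C^2$ estimates up to the flat boundary in terms of their $L^2$ norms. Also $|c_r-c_{\theta r}|\le C_\theta\cE(2r)$ by \eqref{eq:P2}. Hence \eqref{eq:approx} gives
\[
\mathcal H(\theta r)\le C\theta\,\mathcal H(r)+C_\theta\,\omega(r)^{1/2}\cE^*,\qquad \theta\le\tfrac14,\quad\theta r\ge r_0 .
\]
Fix $\theta$ with $C\theta\le\frac12$, and sum over the radii $r=\theta^ir_1/2\ge r_0$. We obtain
\[
\sum\mathcal H(r)\le C\cE(r_1)+C\delta\cE^*,\qquad\delta=r_0^{-1/2}+c_*^{1/2}.
\]
The slopes of the optimal $\Xi$ at consecutive radii differ by at most $C(\mathcal H(r)+\mathcal H(\theta r)+\cE^*/r)$. Therefore
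\begin{equation}\label{eq:W}
\mathcal W(r)\le C\cE(r_1)+C\delta\cE^*,\qquad r_0\le r\le r_1/2 .
\end{equation}

\emph{Step 4: conclusion.} Let $\chi$ be a cutoff between $B_{r/2}$ and $B_r$, and test the equation with $\chi^2u$. The pressure term is at most $Cr^{-1}\int_{B_r}|p-c_r||u|$. On $B_r^+$ we bound $p-c_r$ by \eqref{eq:P2} and $u$ by $\mathcal W(r)$. On $B_r^-$ we bound $u$ and $p-P$ by Lemma~\ref{lem:press}, and $P-c_r$ by $\mathcal W(r)$. The other error terms are at most $C\int_{B_r}(r^{-1}|u||\nabla u|+r^{-2}|u|^2)$. Thus
\[
\cE(r/2)^2\le C\cE(2r)\bigl(\mathcal W(r)+r^{-1}\cE(2r)\bigr).
\]
With \eqref{eq:W} this gives $(\cE^*)^2\le C\cE^*(\cE(r_1)+\delta\cE^*)$. We now fix $r_0$ and $c_*$ so that $C\delta\le\frac12$.
\end{proof}

\begin{cor}\label{cor:green}
Let $y_0\in S$, and let $\ell$ be a linear functional with $|\ell(\phi)|\le\|\phi\|_{y_0}$. Let $G\in V$ be its Green function, defined by $a(G,\phi)=\ell(\phi)$ for all $\phi\in V$. Then $\|\nabla G\|_{L^2}\le C$, and for $r\ge1$ and $y\in S$,
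\begin{equation}\label{eq:decay}
\|\nabla G\|_{L^2(\{|\cdot-y_0|>r\})}\le Cr^{-d/2},\qquad\|G\|_y\le C\langle y-y_0\rangle^{-d}.
\end{equation}
\end{cor}

\begin{proof}
The ball $B_{10d}(y)$ contains a grain, so $\|\phi\|_y\le C\|\nabla\phi\|_{L^2(B_{10d}(y))}$ for $\phi\in V$. This gives the energy bound.

Let $10d\le r\le r_*$, and let $T\in L^2$ vanish on $B_r(y_0)$. Let $v\in V$ solve $a(v,\phi)=\int T:\nabla\phi$. By Proposition~\ref{prop:lip},
\[
\Bigl|\int T:\nabla G\Bigr|=|\ell(v)|\le Cr^{-d/2}\|\nabla v\|_{L^2}\le Cr^{-d/2}\|T\|_{L^2}.
\]
This is the first bound. It extends to $r>r_*$ because the diameter of a curved medium is $O(r_*)$. The second bound follows from the first and Proposition~\ref{prop:lip}, applied in a ball about $y$ of radius comparable to $|y-y_0|$.
\end{proof}

\section{Boundary layer functions}\label{app:bl}

We need a version of Tartar's restriction operator. A cutoff, corrected by Bogovskii's operator on $Y\setminus\overline{Y_S}$, gives a bounded linear map
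\begin{equation}\label{eq:E}
E:\{v\in H^1(Y)^d:\dv v=0\}\to\{v\in H_0^1(Y)^d:\dv v=0\},\qquad Ev=v\ \text{ on }Y_S .
\end{equation}
We write $E_k$ for its translate to the cell $k+Y$.

\subsection{The periodic problem}

Consider a flat medium with rational normal $n=m/|m|$, where $m$ is primitive. Let $\varrho=(y-y_0)\cdot n$, and let $A$ consist of the sites with $\varrho<s$, where $|s|\le d$. The medium is periodic under $\Z^d\cap m^\perp$. A period of $S$ has area $|m|$, and consecutive lattice planes have distance $1/|m|$.

For $\gamma\in\R^d$, the Lax--Milgram lemma gives a unique periodic solenoidal field $\beta=\beta[\gamma]$, vanishing on the grains and of finite energy per period, such that
\[
a_F(\beta,\phi)=\int\vartheta(\varrho)\,\gamma\cdot\phi
\]
for all $\phi$ of the same kind. Here the integrals are over one period. By periodization, the equation also holds on $\R^d$ for compactly supported $\phi\in V$.

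These test fields have no flux through the planes $\{\varrho=t\}$. The matrix $\sC$ of \eqref{eq:CL} satisfies $\sC\gamma\perp n$ and $|F^{-T}n|^2(\det F)^{-1}F^TF\,\sC\gamma\in\gamma+\R n$. So $a_F(\Theta(\varrho)\sC\gamma,\phi)=-\int\vartheta(\varrho)\gamma\cdot\phi$, and
\begin{equation}\label{eq:U}
U[\gamma]=\beta[\gamma]+\Theta(\varrho)\,\sC\gamma
\end{equation}
solves the homogeneous equation. It is the only periodic solution for which $U-\varrho_+\sC\gamma$ has finite energy per period. Indeed, the difference of two such solutions satisfies $\cE(r)\to0$ as $r\to\infty$, so it vanishes by Proposition~\ref{prop:lip}. In particular $U$ does not depend on $y_0$ once $A$ is fixed. It is the Piola transform of the flow $\tilde U$ of Section~\ref{sec:results}, with $\xi$ the tangential part of $F^{-T}\gamma/|F^{-T}n|$.

Testing with tangential fields that depend only on $\varrho$ shows that the mean of $U$ over $\{\varrho=t\}$ is affine in $t$ above the grains. If the last occupied lattice plane is $\{\varrho=s_0\}$, then by the definition of $\sL$ this mean equals
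\begin{equation}\label{eq:meanU}
\sL\gamma+\Bigl(t-s_0-\frac1{2|m|}\Bigr)\sC\gamma .
\end{equation}
The expression $\int\vartheta(\varrho)\gamma'\cdot\beta[\gamma]=a_F(\beta[\gamma'],\beta[\gamma])$ is symmetric in $\gamma$ and $\gamma'$. Since $\sC$ is symmetric, so is $\sL$.

\begin{lem}
\begin{enumerate}
\item[(a)] Let $U_z$ be the flow \eqref{eq:U} for the sites of $\Lambda+z$ with $\varrho<0$. For $\varrho(y)>2d$,
\begin{equation}\label{eq:avg}
\int_YU_z[\gamma](y)\,dz=(\sL+\varrho(y)\sC)\gamma .
\end{equation}
\item[(b)] Let $k$ be a site with $|\varrho(k)|<d$. Let $\beta^-$ and $\beta^+$ belong to the sets $k+\{j:j\cdot m<0\}$ and $k+\{j:j\cdot m\le0\}$. Then
\begin{equation}\label{eq:kink}
-a_F\bigl(\beta^+[\gamma],E_k\beta^-[\gamma']\bigr)=\sC\gamma\cdot\gamma' .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) The average over $z\in\R^d/\Z^d$ is invariant under translations parallel to $S$. So it equals the average of \eqref{eq:meanU}. The number $s_0$ is uniformly distributed in $(-1/|m|,0)$.

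(b) The two sets differ by one grain per period. Test the equation of $\beta^+[\gamma]$ with $\beta^-[\gamma']$ minus the periodic repetition of $E_k\beta^-[\gamma']$. Test the equation of $\beta^-[\gamma']$ with $\beta^+[\gamma]$. By the symmetry noted above, the left-hand side of \eqref{eq:kink} equals
\[
\int\vartheta(\varrho)\gamma\cdot\beta^-[\gamma']-\int\vartheta(\varrho)\gamma'\cdot\beta^+[\gamma]=\int\vartheta(\varrho)\gamma'\cdot(U^-[\gamma]-U^+[\gamma]).
\]
The two sets are lattice translates of each other, and their values of $s_0$ differ by $1/|m|$. By \eqref{eq:meanU}, the planar mean of $U^-[\gamma]-U^+[\gamma]$ is $\sC\gamma/|m|$. A period has area $|m|$.
\end{proof}

\subsection{Comparison of two media}

\begin{lem}\label{lem:compare}
Let $(S,a,A)$ be any medium. Let $(S',a_{F'},A')$ be a periodic flat medium on the same lattice, with boundary layer function $\beta'$. Let $y_0\in S\cap S'$ and $r_0\le R\le r_*/10$, and suppose that $|\varrho-\varrho'|\le1$ on $B_{10R}(y_0)$. Let $\ell$ and $G$ be as in Corollary~\ref{cor:green} for the first medium. Then $\|\beta'[\gamma]\|_{y_0}\le C|\gamma|$, and
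\[
\Bigl|\ell(\beta'[\gamma])-\int\vartheta(\varrho)\gamma\cdot G\Bigr|\le C|\gamma|\Bigl(\frac1R+\mu+\fd+\sum_{r\le2R}\frac1r\sup_{B_r(y_0)}|\varrho-\varrho'|\Bigr).
\]
Here $r\ge1$ is dyadic, $\fd$ is given by \eqref{eq:d}, and $\mu=\eps R+|F-F'|$ with $F$ taken at $y_0$. If the first medium is periodic and flat, then $\int\vartheta(\varrho)\gamma\cdot G=\ell(\beta[\gamma])$.
\end{lem}

\begin{proof}
Let $y_0=0$ and $|\gamma|=1$. Let $Z=Z_R$ be the finite energy flow in the second medium with the force $1_{B_R}\vartheta(\varrho')\gamma$.

\emph{Step 1: bounds for $Z$.} The part of the force in any ball of radius $r$ produces a flow of energy at most $Cr^{d-1}$, by Poincar\'e's inequality near $S'$. Decompose the force dyadically about a point $y\in S'$, and apply Proposition~\ref{prop:lip} to the distant parts. This gives
\begin{equation}\label{eq:Z1}
\fint_{B_r(y)}|\nabla Z|^2\le C/r\quad(r\ge1),\qquad\|Z\|_y\le C .
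\end{equation}
Also, $Z$ is a sum of $O(R^{d-1})$ bounded multiples of Green functions with poles in $B_{2R}$. By \eqref{eq:decay},
\begin{equation}\label{eq:Z2}
\|\nabla Z\|_{L^2(\R^d\setminus B_{3R})}\le CR^{d/2-1}.
\end{equation}

The field $\beta'-Z_R$ is a solution in $B_R$, and its mean square gradient there tends to $0$ as $R\to\infty$. By Proposition~\ref{prop:lip}, $\ell(Z_R)\to\ell(\beta')$. Hence $\ell(\beta')=\int\vartheta(\varrho')\gamma\cdot G'$, where $G'$ is the Green function of the second medium. This proves the last assertion of the lemma. With \eqref{eq:decay} it also gives
\begin{equation}\label{eq:Z3}
|\ell(\beta')|\le C,\qquad|\ell(\beta')-\ell(Z)|\le C/R .
\end{equation}

\emph{Step 2: a cross test.} Put
\[
\hat Z=Z-\sum_{k\in A\setminus A'}E_kZ,\qquad\hat G=G-\sum_{k\in A'\setminus A}E_kG,
\]
where the sums are restricted to $|k|\le8R$. In $B_{7R}$, the field $\hat Z$ vanishes on the grains of $A$, and $\hat G$ vanishes on those of $A'$. Let $\chi$ be a cutoff between $B_{4R}$ and $B_{5R}$, and let $q,q'$ be the pressures of $G,Z$. Then
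\begin{align*}
a(G,\chi\hat Z)-\int q\,\nabla\chi\cdot\hat Z&=\ell(\hat Z),\\
a_{F'}(Z,\chi\hat G)-\int q'\,\nabla\chi\cdot\hat G&=\int_{B_R}\vartheta(\varrho')\gamma\cdot\hat G .
\end{align*}
We subtract these identities and estimate the terms one by one.

The pressure terms do not change if a constant is subtracted from the pressure. By \eqref{eq:P3}, \eqref{eq:decay} and \eqref{eq:Z2}, they are at most $CR^{-d/2}R^{d/2-1}=C/R$.

All sites of $A\triangle A'$ in $B_{8R}$ lie within a bounded distance of $S$ and $S'$. By \eqref{eq:decay} and \eqref{eq:Z1}, removing the hats from the remaining terms costs at most $C\fd$.

The integrand of $a_{F'}(G,\chi Z)-a_{F'}(Z,\chi G)$ is supported where $\nabla\chi\ne0$. By \eqref{eq:P1}, \eqref{eq:decay} and \eqref{eq:Z2}, this difference is at most $C/R$.

Finally, in $B_{5R}$ the integrand of $a-a_{F'}$ is bounded by
\[
C\mu\,(|\nabla u|+|u|/\langle y\rangle)(|\nabla\phi|+|\phi|/\langle y\rangle).
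\]
On dyadic annuli, \eqref{eq:P1}, \eqref{eq:decay} and \eqref{eq:Z1} therefore give
\[
|(a-a_{F'})(G,\chi Z)|\le C\mu\sum_rr^{-d/2}r^{(d-1)/2}\le C\mu .
\]
We have shown that
\[
\Bigl|\ell(Z)-\int_{B_R}\vartheta(\varrho')\gamma\cdot G\Bigr|\le C(R^{-1}+\mu+\fd).
\]
By \eqref{eq:decay}, replacing $\varrho'$ by $\varrho$ costs the dyadic sum in the statement, and extending the integral beyond $B_R$ costs $C/R$. Together with \eqref{eq:Z3}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:L}]
Symmetry was shown above. By \eqref{eq:avg} and Lemma~\ref{lem:compare}, applied to a flat medium and itself, $\sL$ is bounded. So we may assume that $\theta$ is small.

Consider the flat media for $(F,n)$ and $(F',n')$ on the lattice $\Z^d+z$, both cut by planes through the origin. Apply Lemma~\ref{lem:compare} with $R=1/(10\theta)$. Averaging over $z$ turns $\fd$ into an integral over a wedge of angle $O(\theta)$, which is at most $C\theta\log R$. Hence
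\[
\Bigl\|\int_Y(\beta_z[\gamma]-\beta_z'[\gamma])\,dz\Bigr\|_0\le C|\gamma|\,\theta\log(1/\theta).
\]
By \eqref{eq:U} and \eqref{eq:avg}, the average of $\beta_z[\gamma]$ equals $(\sL+t_0\sC)\gamma$ where $\varrho>4d+1$, with $t_0=\int t\vartheta(t)\,dt$. The same holds for $\beta'_z$. Since $\sC$ and the factors in \eqref{eq:CL} are smooth, the claim follows.
\end{proof}

\section{Estimates for the discrepancy}

The following is a localized mean square version of the classical lattice point estimate of van der Corput and Hlawka \cite{Hl}, and we use their smoothing method.

\begin{prop}\label{prop:lattice}
If the Gaussian curvature of $\Sigma$ does not vanish, then $\|b^\eps\|_{H^{-1/2}(\Sigma)}$ is $O(\eps^{3/2})$ for $d\ge3$ and $O(\eps^{4/3})$ for $d=2$. If $n(x)\notin\R\Z^d$ for almost every $x\in\Sigma$, it is $o(\eps)$.
\end{prop}

\begin{proof}
Let $N\ge N_0$ be dyadic, with $N_0$ large. An \emph{$N$-bump at $x\in\Sigma$} is a function $\varphi$ supported in $B_{C/N}(x)$ such that $|\nabla^j\varphi|\le CN^j$ up to a large fixed order. Let $M_N(x)$ be the supremum of $N^{d-1}|\int_\Sigma b^\eps\varphi|$ over all such bumps. The characterization of $H^{-1/2}$ by compactly supported wavelets \cite{Me}, used in local charts, gives
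\begin{equation}\label{eq:wave}
\|b^\eps\|_{H^{-1/2}(\Sigma)}^2\le C\sum_NN^{-1}\|M_N\|_{L^2(\Sigma)}^2 .
\end{equation}
Since $M_N\le C\eps$, the terms with $N>1/\eps$ contribute $O(\eps^3)$. Let $N\le1/\eps$. Every bump is a difference of two nonnegative ones, so we assume $\varphi\ge0$.

\emph{Step 1: Poisson summation.} Normal coordinates and the midpoint rule give
\[
\int_\Sigma b^\eps\varphi=\int_D\varphi-\eps^d\sum_{\eps k\in D}\varphi(\eps k)+O(\eps^2N^{2-d}).
\]
Let $0<\delta\le2$ and $D_\pm=\{\rho<\pm\delta\eps\}$. Let $\eta\ge0$ be a smooth mollifier supported in the unit ball. The function $\varphi1_D$ lies between $(\varphi1_{D_-})*\eta_{\delta\eps}$ and $(\varphi1_{D_+})*\eta_{\delta\eps}$, up to an error $O(\delta\eps N)$ supported in a ball of radius $C/N$. Poisson's formula therefore yields
\begin{equation}\label{eq:poisson}
N^{d-1}\Bigl|\int_\Sigma b^\eps\varphi\Bigr|\le C\eps(\delta+\eps N)+\sum_\pm\sum_{m\ne0}|\hat\eta(\delta m)|\,N^{d-1}|I_\pm(m)|,
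\end{equation}
where $I_\pm(m)=\int_{D_\pm}\varphi\,e^{2\pi i\,m\cdot x'/\eps}\,dx'$.

Integrate by parts $d+1$ times in the direction $m$. Up to a remainder $O(N^{-d}(\eps N/|m|)^{d+1})$, the integral $I_\pm(m)$ becomes $\eps/|m|$ times an oscillatory integral over $\partial D_\pm$ whose amplitude is a bump. The remainders contribute $O(\eps^2N)$ to \eqref{eq:poisson}.

\emph{Step 2: nonvanishing curvature.} Let $Q\le|m|<2Q$ with $Q$ dyadic. Let $\theta_m(x)$ be the angle between the lines $\R m$ and $\R n(x)$. Put
\[
\alpha=\Bigl(1+\frac Q{\eps N^2}\Bigr)^{-(d-1)/2},\qquad\tau=\frac{\eps N}Q+\frac1N .
\]
The oscillatory integral is at most $CN^{1-d}\alpha\,(1+\theta_m/\tau)^{-d}$. For $\theta_m\le C/N$, this is the stationary phase bound after rescaling by $N$. For larger $\theta_m$, the rescaled phase has a gradient of size
\[
\frac{Q\theta_m}{\eps N}=\frac{\theta_m}\tau\Bigl(1+\frac Q{\eps N^2}\Bigr)\ge\frac Q{\eps N^2},
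\]
which also bounds its higher derivatives, and the estimate follows by repeated integration by parts.

So the frequencies of size $Q$ contribute at most $C\eps(1+\delta Q)^{-d}m_Q(x)$ to \eqref{eq:poisson}, where
\[
m_Q(x)=\frac\alpha Q\sum_{Q\le|m|<2Q}\bigl(1+\theta_m(x)/\tau\bigr)^{-d}.
\]
Counting lattice points near a line gives $\|m_Q\|_{L^\infty}\le C\alpha(1+Q\tau)^{d-1}$. Since the Gauss map is a local diffeomorphism, $\|m_Q\|_{L^1}\le C\alpha(Q\tau)^{d-1}$. We have $\alpha(Q\tau)^{(d-1)/2}=(\eps N)^{(d-1)/2}$ and $1+Q\tau\le2+Q/N$. Hence
\[
\|m_Q\|_{L^2(\Sigma)}\le C\bigl(\eps(N+Q)\bigr)^{(d-1)/2}.
\]
Summation over $Q$ yields
\[
\eps^{-1}\|M_N\|_{L^2}\le C\bigl(\delta+\eps N+(\eps N)^{(d-1)/2}\log(4/\delta)+(\eps/\delta)^{(d-1)/2}\bigr).
\]
With $\delta=\eps^{(d-1)/(d+1)}+\eps N$, we obtain
\[
\eps^{-1}\|M_N\|_{L^2}\le C\bigl(\eps^{(d-1)/(d+1)}+\eps N+(\eps N)^{(d-1)/2}\log(4/(\eps N))\bigr).
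\]
Insert this in \eqref{eq:wave}. The result is $O(\eps^3)$ for $d\ge3$, and $O(\eps^{8/3}+\eps^3\log^3(1/\eps))$ for $d=2$.

\emph{Step 3: irrational normals.} Fix $N$, $\varphi$ and $\delta$, and let $\eps\to0$. For each $m\ne0$, the function $x\mapsto m\cdot x$ has a nonzero gradient almost everywhere on $\Sigma$. So it maps surface measure to an absolutely continuous measure on the line. Parametrize $\partial D_\pm$ by $x\pm\delta\eps n(x)$. The Riemann--Lebesgue lemma then gives $I_\pm(m)=o(\eps)$.

Since $|I_\pm(m)|\le C\eps/|m|$, dominated convergence in \eqref{eq:poisson} shows that $\limsup\eps^{-1}|\int_\Sigma b^\eps\varphi|\le C\delta$. As $\delta$ is arbitrary, the bounded functions $b^\eps/\eps$ tend to zero weakly in $L^2(\Sigma)$, and hence strongly in $H^{-1/2}(\Sigma)$.
\end{proof}

\end{document}
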